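\documentclass[oneside, a4paper]{amsart}

\usepackage{amssymb, mathtools}

\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\R}{R}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\tr}{tr}
\newcommand{\bP}{\overline{P}}
\newcommand{\bN}{\overline{N}}
\newcommand{\bU}{\overline{U}}
\newcommand{\bfG}{\mathbf{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}

\title{On the Irreducible Mod $p$ Representations of Covering Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
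We classify the irreducible admissible representations in characteristic $p$ of an arbitrary finite central extension of a reductive group over a local field of residue characteristic $p$, in terms of supercuspidal representations.
This extends the theorem of Abe, Henniart, Herzig and Vign\'eras to all covering groups.
The proof combines the comparison between small and parabolic induction of Hoff, Meier and Spie{\ss} with an argument about galleries in the building.
We also determine the composition factors of every representation parabolically induced from an irreducible admissible one.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\bfG$ be a connected reductive group over a non-archimedean local field $F$ of residue characteristic $p$, and let
\[
1 \longrightarrow \mu \longrightarrow G \longrightarrow \bfG(F) \longrightarrow 1
\]
be a topological central extension by a finite group $\mu$.
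We call $G$ a \emph{covering group}; the main examples are the metaplectic groups and the covers of Brylinski and Deligne \cite{BD}.
We study the irreducible admissible representations of $G$ over a field $C$ of characteristic $p$.
The $p$-part of $\mu$ acts trivially on all of them, so we assume that $p$ does not divide $|\mu|$.
Such a representation is \emph{supercuspidal} if it is not a subquotient of a representation induced from an irreducible admissible representation of a proper Levi subgroup.

For $\mu = 1$ the classification in terms of supercuspidal representations is due to Barthel and Livn\'e for $\mathrm{GL}_2$ \cite{BL}, to Herzig for $\mathrm{GL}_n$ \cite{Her}, to Abe for split groups \cite{Abe}, and to Abe, Henniart, Herzig and Vign\'eras in general \cite{AHHV}; see \cite{HV} for arbitrary coefficient fields.
These proofs pass through the weights of a special parahoric subgroup, the mod $p$ Satake transform and a change of weight theorem.
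Our first result is the classification for every covering group.

To state it, let $\Delta$ be the set of simple roots.
For $J \subseteq \Delta$ let $M_J \subseteq G$ be the preimage of the standard Levi subgroup and $H_J \subseteq M_J$ the subgroup generated by the canonical lifts of its root groups, and put $Z = M_{\emptyset}$.
Given a supercuspidal representation $\sigma$ of $M_J$ we set
\[
D \, = \, \Delta(\sigma) \, \coloneqq \, J \cup \{ \alpha \in \Delta \mid \alpha \perp J \text{ and } Z \cap H_{\alpha} \text{ acts trivially on } \sigma \} \, .
\]
Then $\sigma$ extends to a representation $e_D(\sigma)$ of $M_D$ that is trivial on $H_{D \setminus J}$.
For $J \subseteq Q \subseteq D$ let $\St_Q^D$ be the generalized Steinberg representation of $M_D$, and let $I(J, \sigma, Q)$ be the parabolic induction of $e_D(\sigma) \otimes \St_Q^D$ to $G$.

\begin{theoremletter}[\ref{thm-classification}, \ref{cor-supercuspidal}] \label{A}
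The assignment $(J, \sigma, Q) \mapsto I(J, \sigma, Q)$ is a bijection from the isomorphism classes of triples as above onto the isomorphism classes of irreducible admissible representations of $G$ over $C$.
\end{theoremletter}

No restriction is placed on $\bfG$, on the cover, on $p$ or on the characteristic of $F$.
For the double cover of $\mathrm{SL}_2(F)$ with $p$ odd the classification was obtained by Peskin \cite{Pes}, and for that of $\mathrm{Sp}_{2n}(F)$ by Kozio{\l} and Peskin \cite{KP}, who adapt the method of weights.
Witthaus \cite{Wit} studies the double cover of $\mathrm{GL}_2(\mathbb{Q}_p)$.
We know of no earlier result for covers of higher degree.
We do not address the existence of supercuspidal representations, nor a description of them through a Satake transform.

Theorem \ref{A} leads to an exact reducibility criterion.

\begin{theoremletter}[\ref{cor-length}] \label{B}
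Let $\tau$ be the irreducible admissible representation of $M_L$ attached to a triple $(J, \sigma, Q)$ for $M_L$.
Its parabolic induction to $G$ is multiplicity free of length $2^{|\Delta(\sigma) \setminus L|}$.
In particular it is irreducible if $\mu$ acts faithfully on $\tau$ and $\mu \cap H_{\alpha} \neq 1$ for all $\alpha \in \Delta \setminus L$.
\end{theoremletter}

For example, on a Kazhdan--Patterson cover of $\mathrm{GL}_r(F)$ of degree $n > 1$ prime to $p$, parabolic induction preserves the irreducibility of admissible genuine representations.

The starting point of the proofs is the comparison theorem of Hoff, Meier and Spie{\ss} \cite[Theorem B]{HMS}, which they use to compute the derived functors of ordinary parts for $\mu = 1$.
It requires only an Iwahori decomposition and no theory of weights, and this is why it extends to covering groups.
Let $P = MN$ be a parabolic subgroup, $K$ a suitable open pro-$p$ subgroup and $T$ the Hecke operator of a contracting element of the centre of $M$.

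\begin{theoremletter}[\ref{thm-comparison}] \label{C}
There is an isomorphism of smooth $G$-representations
\[
(\ind_K^G \one)[T^{-1}] \, \cong \, \Ind_{\bP}^G \ind_{K \cap M}^M \one \, .
\]
\end{theoremletter}

Thus an irreducible admissible representation is a quotient of a proper parabolic induction unless all these operators $T$ are nilpotent on it.
In the nilpotent case we show in Section \ref{sec-nilpotent} that the transfer maps between the invariants of distant pro-$p$ Iwahori subgroups vanish.
We then follow a vector along a gallery as far as it survives and examine it at each panel of the last chamber.
The outcome is that each isotropic simple factor either acts trivially or has vanishing Jacquet modules.
This dichotomy takes the place of the change of weight theorem, and Theorem \ref{A} follows from it by induction on the rank in Section \ref{sec-classification}.

Several ideas are taken from the case $\mu = 1$.
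The triples are those of \cite{AHHV}.
Ordinary parts are used in the classification in \cite{Her}, and supercuspidality is characterized through the two adjoints of parabolic induction in \cite{AHV}.
The vector at the end of the gallery is modelled on the characters of the affine Hecke algebra that occur in supersingular Hecke modules \cite{Oll, Vig3}.
The only classification result we assume is the irreducibility of the generalized Steinberg representations of linear groups.

\section{Setup and Notation} \label{sec-setup}

\subsection*{Smooth representations}

All representations are smooth and over $C$.
A non-zero representation of a pro-$p$ group has a non-zero fixed vector.
Hence every non-zero admissible representation contains an irreducible one: fix an open pro-$p$ subgroup $K$, choose a non-zero subrepresentation $V$ with $\dim V^K$ minimal, and take the subrepresentation generated by $V^K$.

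\subsection*{Covering groups}

As $p \nmid |\mu|$, every closed pro-$p$ subgroup of $\bfG(F)$ lifts uniquely to $G$, by the Schur--Zassenhaus theorem.
The same follows for the unipotent subgroups used below, which are increasing unions of pro-$p$ groups.
These lifts are compatible with inclusions, intersections and conjugation, and we identify such subgroups with their lifts.

Fix a maximal split torus $\mathbf{S}$ and a base $\Delta$ of its root system $\Phi$.
Let $Z$ and $\cN$ be the preimages in $G$ of the centralizer and the normalizer of $\mathbf{S}$, and let $U_a$ be the root group of a reduced root $a$ (it contains $U_{2a}$).
A \emph{parabolic subgroup} $P = MN$ of $G$ will always be the preimage of a parabolic subgroup containing $\mathbf{S}$, with $Z \subseteq M$ and opposite $\bP = M \bN$.
For $J \subseteq \Delta$ we have the standard one $P_J = M_J N_J$, the Weyl group $W_J$, and the group $H_J$ generated by the root groups of $M_J$.
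Note that $M_J$ is again a covering group.
By \cite{BT} we have $M_J = Z H_J$, and $H_J$ is normal in $M_J$.
If $J \perp J'$, then $H_J$ and $H_{J'}$ commute, by the uniqueness of lifts.

An element $b \in Z$ is \emph{contracting} for $P$ if it is central in $M$, its image lies in $\mathbf{S}(F)$, and $|a(b)| < 1$ for the roots $a$ of $N$.
To obtain one, lift a suitable element of the split centre of the Levi subgroup and raise it to the power $|\mu|$.

For $J \subseteq L \subseteq \Delta$ we write $\Ind_J^L$ for unnormalized smooth induction from $\bP_J \cap M_L$ to $M_L$.
It is exact, commutes with direct sums and preserves admissibility.
Its left adjoint $\Jac_J^L$ takes coinvariants under $\bN_J \cap M_L$.
By the adjoint functor theorem it also has a right adjoint $\R_J^L$, cf.\ \cite{Vig2}.
All three functors are transitive, and we omit the superscript when $L = \Delta$.
An irreducible admissible representation $\sigma$ of $M_L$ is \emph{cuspidal} if $\Jac_J^L \sigma = 0$ and $\R_J^L \sigma = 0$ for all $J \subsetneq L$.

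For $\mu = 1$ the following lemma is in \cite[II.7]{AHHV}.

\begin{lemma} \label{lem-generation}
The group $Z \cap H_J$ is generated by the groups $Z_{\alpha} \coloneqq Z \cap H_{\alpha}$ for $\alpha \in J$.
\end{lemma}

\begin{proof}
Let $Z'$ be the group they generate.
Choose $n_{\alpha} \in H_{\alpha} \cap \cN$ representing the simple reflection, so that $H_{\alpha} = U_{\alpha} Z_{\alpha} \sqcup U_{\alpha} n_{\alpha} Z_{\alpha} U_{\alpha}$.
We have $n_{\alpha}^2 \in Z_{\alpha}$ and $[n_{\alpha}, Z] \subseteq Z_{\alpha}$, so $Z'$ is normal in $\cN' \coloneqq \langle Z', n_{\alpha} \mid \alpha \in J \rangle$.

Let $m$ be the order of the product of the reflections in $\alpha \neq \beta$, and let $y = n_{\beta} n_{\alpha} n_{\beta} \cdots$ have $m - 1$ factors.
Then $y H_{\gamma} y^{-1} = H_{\alpha}$ for the root $\gamma \in \{\alpha, \beta\}$ that would come next in this product.
Hence $y n_{\gamma} y^{-1} \in n_{\alpha} Z_{\alpha}$, which is the braid relation modulo $Z'$.
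So $\cN'/Z'$ is a quotient of $W_J$.
As it also maps onto $W_J$, we get $\cN' \cap Z = Z'$.

Let $U = N_{\emptyset} \cap M_J$ and write $U = U^{\alpha} U_{\alpha}$, where $U^{\alpha} = N_{\alpha} \cap M_J$ is normalized by $H_{\alpha}$.
For $n \in \cN'$ we have $H_{\alpha} U n U = U^{\alpha} H_{\alpha} n U$.
After possibly replacing $n$ by $n_{\alpha} n$ we have $n^{-1} U_{\alpha} n \subseteq U$, and then this set lies in $U \cN' U$.
The $H_{\alpha}$ generate $H_J$, so $H_J \subseteq U \cN' U$.
The Bruhat decomposition now gives $Z \cap H_J \subseteq Z \cap \cN' = Z'$.
\end{proof}

\subsection*{The building}

The group $G$ acts on the reduced building of $\bfG(F)$, which is a product of irreducible buildings indexed by the connected components of $\Delta$.
Let $\cA$ be the apartment of $\mathbf{S}$.
For a facet $x$ let $K_x \subseteq G$ be the pro-$p$ radical of its parahoric subgroup.
Let $Z^0$ be the preimage of the parahoric subgroup of the centralizer of $\mathbf{S}$, and $Z^1$ its pro-$p$ radical.
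We use the following standard facts, see \cite{Tits} and \cite[\S 3]{Vig1}.
They pass from $\bfG(F)$ to $G$ because each concerns either subgroups of a single pro-$p$ group or full preimages.

\begin{enumerate}
\item[(B1)]
Let $c \subseteq \cA$ be a chamber and $P = MN$ a parabolic subgroup.
Then $G = P \cN K_c$, and $K_c \cap Z = Z^1$.
The group $K_c$ has an Iwahori decomposition with respect to $(N, M, \bN)$, and $K_c \cap M$ is a pro-$p$ Iwahori subgroup of $M$.
The group $K_c \cap U_a$ depends only, and monotonically, on the position of $c$ relative to the walls parallel to $\ker a$, and these groups exhaust $U_a$.

\item[(B2)]
Let $c \neq c'$ be chambers of $\cA$ with a common panel $x$.
Then $K_x = K_c \cap K_{c'}$, and $K_c/K_x$ is a non-trivial $p$-group acting simply transitively on the chambers other than $c$ that contain $x$.
We have $K_c = (K_c \cap U_a) K_x$ for the reduced root $a$ with $K_{c'} \cap U_a \subsetneq K_c \cap U_a$.
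The preimage of the parahoric subgroup of $x$ normalizes $K_x$ and equals $Z^0 K_c \sqcup K_c s_x Z^0 K_c$, where $s_x \in \cN$ acts on $\cA$ by the reflection fixing $x$.

\item[(B3)]
If $c'$ lies on a minimal gallery from $c$ to $c''$, then
\[
K_c \cap K_{c''} \, \subseteq \, K_{c'} \, = \, (K_{c'} \cap K_{c''})(K_{c'} \cap K_c) \, .
\]
\end{enumerate}

\section{Localized Small Induction on a Covering Group} \label{sec-comparison}

Fix a parabolic subgroup $P = MN$ and a contracting element $b$.
Fix also an open pro-$p$ subgroup $K$ with Iwahori decomposition $K = N_0 M_0 \bN_0$ such that $b N_0 b^{-1} \subseteq N_0$ and $b^{-1} \bN_0 b \subseteq \bN_0$.
In this section we prove Theorem \ref{C}.
We follow \cite[\S 3]{HMS}, but write the sheaf-theoretic argument given there in terms of elements.

We denote the standard bases of $\ind_K^G \one = C[G/K]$ and $\ind_{M_0}^M \one = C[M/M_0]$ by $[g]$ and $[m]$.
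As $KbK$ is the disjoint union of the cosets $nbK$ for $n \in N_0/bN_0b^{-1}$, there is a $G$-endomorphism $T = T_b$ of $C[G/K]$ with
\[
T^r [g] \, = \, \sum_{n \in N_0/b^r N_0 b^{-r}} [g n b^r] \qquad (r \geq 0) \, .
\]
For a representation $V$ it induces the operator $v \mapsto \sum_{n \in N_0/b N_0 b^{-1}} n b v$ on $V^K$.
The same formula defines $T_b$ on $V^{N_0}$.

Let $f_0 \in \Ind_{\bP}^G C[M/M_0]$ be the function with support $\bP K = \bP N_0$ and $f_0(\bar{n} m n) = [m]$.
It is fixed by $K$, so $[1] \mapsto f_0$ defines a $G$-map
\[
\Psi \colon C[G/K] \longrightarrow \Ind_{\bP}^G C[M/M_0] \, .
\]
Let $\beta$ be the automorphism of the target induced by the action of $b$ on $C[M/M_0]$.
The function $b^r f_0$ has support $\bP\, b^r N_0 b^{-r}$ and takes the value $[b^r]$ on $b^r N_0 b^{-r}$.
Since
\begin{equation} \label{eq-partition}
\bP K \, = \, \bigsqcup_{n \in N_0/b^r N_0 b^{-r}} \bP K (n b^r)^{-1} \, ,
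\end{equation}
it follows that $\Psi T = \beta \Psi$.

The next lemma is the computation of the stalk at the base point of the flag variety.
Let $\rho$ be the projection of $C[G/K]$ onto the span of the cosets contained in $\bP K$, and regard $C[M/M_0]$ as a subspace of $C[G/K]$.

\begin{lemma} \label{lem-stalk}
For $\xi \in C[G/K]$ and all large $r$ we have $\rho(T^r \xi) = b^r \cdot \Psi(\xi)(1)$.
\end{lemma}

\begin{proof}
We may take $\xi = [g]$.
If $g \notin \bP K$, both sides vanish by \eqref{eq-partition}.
Otherwise we may assume $g = m \bar{n}$ with $m \in M$ and $\bar{n} \in \bN$.
Then $\Psi(\xi)(1) = [m]$, and \eqref{eq-partition} gives $\rho(T^r \xi) = [m \bar{n} b^r]$.
This equals $[m b^r]$ as soon as $b^{-r} \bar{n} b^r \in \bN_0$.
\end{proof}

\begin{theorem} \label{thm-comparison}
The map $\Psi$ induces an isomorphism $C[G/K][T^{-1}] \cong \Ind_{\bP}^G C[M/M_0]$.
\end{theorem}

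\begin{proof}
Suppose that $\Psi(\xi) = 0$, and choose a compact set $\Omega$ with $G = \bP \Omega$.
The vectors $h \xi$ for $h \in \Omega$ are finite in number.
By Lemma \ref{lem-stalk} there is thus an $r$ with $\rho(h T^r \xi) = 0$ for all $h \in \Omega$.
For any $g \in G$ we can write $g^{-1} \in \bP h$ with $h \in \Omega$, so that $hg \in \bP$.
The coefficient of $[g]$ in $T^r \xi$ is that of $[hg]$ in $h T^r \xi$, hence zero.
So $T^r \xi = 0$, which proves injectivity.

The function $\beta^{-r} \Psi([m b^r])$ has support $\bP N'$ with $N' = m b^r N_0 b^{-r} m^{-1}$, and it takes the value $[m]$ on $N'$.
These groups $N'$ shrink to $1$ as $r$ grows.
Therefore the $N$-translates of these functions span all functions supported in the open cell $\bP N$.
The $G$-translates of the latter span the whole induced representation.
\end{proof}

We write $\R_P$ for the right adjoint of $\Ind_{\bP}^G$.
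The first assertion below is the analogue of the description of $\R_P$ in \cite[\S 4]{HMS}.

\begin{cor} \label{cor-criterion}
Let $V$ be an admissible representation of $G$.
Then $(\R_P V)^{M_0} \cong \varprojlim_T V^K$, and $\R_P V$ is admissible.
Moreover, for any chamber $c \subseteq \cA$ the following are equivalent.
\begin{enumerate}
\item $\R_P V = 0$.
\item $T_b$ is nilpotent on $V^{K_c}$.
\item $T_b$ is locally nilpotent on $V^{K_c \cap N}$.
\end{enumerate}
\end{cor}

\begin{proof}
By adjunction and Theorem \ref{thm-comparison} we have
\[
(\R_P V)^{M_0} \, \cong \, \Hom_G \bigl( C[G/K][T^{-1}], V \bigr) \, \cong \, \varprojlim_T V^K \, .
\]
As $V^K$ is finite-dimensional, so is this limit, and it vanishes exactly when $T$ is nilpotent on $V^K$.
As $M_0$ is an open pro-$p$ subgroup of $M$, it also vanishes exactly when $\R_P V = 0$.

Apply this to $K = K_c$ and to $K = (K_c \cap N) K'$, where $K'$ runs through the Moy--Prasad subgroups of positive depth at an interior point of $c$.
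For the latter groups $M_0$ becomes arbitrarily small, and the spaces $V^K$ exhaust $V^{K_c \cap N}$.
\end{proof}

\section{Representations Killed by the Right Adjoints} \label{sec-nilpotent}

Fix an irreducible admissible representation $\tau$ of $G$ with $\R_J \tau = 0$ for all $J \subsetneq \Delta$.
By conjugation we then have $\R_P \tau = 0$ for every proper parabolic subgroup $P$.
Our aim is the dichotomy in Theorem \ref{thm-dichotomy}.

\subsection{Transfer along Galleries}

For chambers $c$ and $c'$ of the building we define
\[
\tr_{c', c} \colon \tau^{K_c} \longrightarrow \tau^{K_{c'}} \, , \qquad v \mapsto \sum_{u \in K_{c'}/(K_c \cap K_{c'})} u v \, .
\]
If $c'$ lies on a minimal gallery from $c$ to $c''$, then (B3) identifies $K_{c'}/(K_c \cap K_{c'})$ with $(K_{c'} \cap K_{c''})/(K_c \cap K_{c''})$.
Hence in this case
\begin{equation} \label{eq-transitive}
\tr_{c'', c} \, = \, \tr_{c'', c'} \circ \tr_{c', c} \, .
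\end{equation}

\begin{lemma} \label{lem-far}
We have $\tr_{c'', c} = 0$ whenever $c$ and $c''$ are sufficiently far apart.
\end{lemma}

\begin{proof}
We may assume that both chambers lie in $\cA$.
Let $d = \dim \tau^{K_c}$, which is independent of $c$.
Fix a contracting element $b$ for each of the finitely many maximal parabolic subgroups.
For every chamber $c_1 \subseteq \cA$ and $v \in \tau^{K_{c_1}}$ we have $\tr_{c_1, b^d c_1}(b^d v) = T_b^d v$, and this vanishes by Corollary \ref{cor-criterion}.
Taking $c_1 = b^{-d} c$, we get $\tr_{b^{-d} c, c} = 0$.

Pick interior points $y \in c$ and $y'' \in c''$, and a positive system for which $y'' - y$ is dominant.
If the chambers are far apart, then $\alpha(y'' - y)$ is large for some simple root $\alpha$ of this system.
One of the elements $b^{-1}$ translates $\cA$ by a positive multiple $\nu$ of the fundamental coweight dual to $\alpha$.
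For every positive root $a$ with $a(\nu) \neq 0$ we then have
\[
a(y'' - y) \, \geq \, \alpha(y'' - y) \, \geq \, d \cdot a(\nu) \, .
\]
So every wall separating $c$ from $b^{-d} c$ separates $c$ from $c''$.
This means that $b^{-d} c$ lies on a minimal gallery from $c$ to $c''$, and we conclude by \eqref{eq-transitive}.
\end{proof}

\subsection{The Last Chamber}

For a panel $x$ of a chamber $c \subseteq \cA$ we let $a_x$ and $s_x$ be the root and the element from (B2).

\begin{lemma} \label{lem-panels}
There are a chamber $c \subseteq \cA$ and a non-zero subspace $V_0 \subseteq \tau^{K_c}$ such that each panel $x$ of $c$ has at least one of the following properties.
\begin{enumerate}
\item $V_0$ maps to zero in the coinvariants $\tau_{U_{a_x}}$.
\item $s_x V_0 = V_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a chamber $c_0$ and $0 \neq v_0 \in \tau^{K_{c_0}}$.
By Lemma \ref{lem-far} there is a chamber $c$ at maximal distance from $c_0$ such that $v \coloneqq \tr_{c, c_0} v_0 \neq 0$.
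After translating by an element of $G$ we may assume $c \subseteq \cA$.

Let $x$ be a panel of $c$ and $c'$ the other chamber of $\cA$ containing $x$.
If $c$ is not the chamber at $x$ closest to $c_0$, then by \eqref{eq-transitive} the vector $v$ lies in the image of the map $\sum_{u \in K_c/K_x} u$ on $\tau^{K_x}$.
If it is, then $\tr_{c', c} v = \tr_{c', c_0} v_0 = 0$ by maximality.
Both conditions define $Z^0$-stable subspaces of $\tau^{K_c}$.
Let $V_0$ be an irreducible $Z^0$-subrepresentation of the span of $Z^0 v$.
Then, for each $x$, one of the two conditions holds on all of $V_0$.

In the first case the representatives $u$ can be taken in $U_{a_x}$, and their number is divisible by $p$.
This gives (1).

Now suppose that $\tr_{c', c}$ vanishes on $V_0$, and write $s = s_x$.
By (B2) each non-trivial $k \in K_{c'}/K_x$ lies in $u_k s z_k K_c$ with $u_k \in K_c \cap U_{a_x}$ and $z_k \in Z^0$.
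The relation $kc = u_k c'$ determines $u_k$ modulo $K_x$, and then $z_k$ is determined modulo $Z^1$.
Our assumption reads
\begin{equation} \label{eq-relation}
w \, = \, - \sum_{k \neq 1} u_k s z_k w \qquad \text{for all } w \in V_0 \, .
\end{equation}
Let $\gamma$ be the endomorphism $\sum_{k \neq 1} z_k$ of $V_0$.
Conjugation by $z \in Z^0$ permutes the $k$ and replaces $z_k$ by $(s^{-1} z s) z_k z^{-1}$.
Hence $\gamma z = (s^{-1} z s) \gamma$, and the kernel of $\gamma$ is $Z^0$-stable.
So $\gamma$ is either zero or bijective.

If $\gamma = 0$, then \eqref{eq-relation} gives (1).
If $\gamma$ is bijective, consider the local ring $\Lambda = C[K_c/K_x]$ and the $\Lambda$-linear map
\[
\theta \colon \Lambda \otimes_C V_0 \longrightarrow \tau^{K_x} \, , \qquad u \otimes w \mapsto u s w \, .
\]
The elements $\sum_{k \neq 1} u_k \otimes z_k w$ reduce to $\gamma w$ modulo the augmentation ideal, so they generate $\Lambda \otimes_C V_0$ by Nakayama's lemma.
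By \eqref{eq-relation} their images under $\theta$ lie in $V_0$, which is fixed by $K_c$.
Thus the image of $\theta$ lies in $V_0$.
In particular $s V_0 \subseteq V_0$, and (2) follows by comparing dimensions.
\end{proof}

\begin{theorem} \label{thm-dichotomy}
Let $\Delta'$ be a connected component of $\Delta$.
Then either $H_{\Delta'}$ acts trivially on $\tau$, or $\Jac_J \tau = 0$ for all $J \subseteq \Delta$ with $\Delta' \not\subseteq J$.
\end{theorem}

\begin{proof}
Take $c$ and $V_0$ as in Lemma \ref{lem-panels}, and consider the panels of $c$ that belong to the factor $\Delta'$ of the building.
Suppose that all of them have property (2).
Then $V_0$ is fixed by $K_{wc}$ for every $w$ in the affine Weyl group of $\Delta'$.
By (B1) it is fixed by all root groups of $\Delta'$, hence by $H_{\Delta'}$.
This group is normal and $\tau$ is irreducible, so it acts trivially.

Otherwise one of these panels, say $x_0$, does not have property (2).
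It suffices to show that $\tau_N = 0$ for every maximal parabolic subgroup $P = MN$ with $N \subseteq H_{\Delta'}$.
Let $\phi \colon \tau \to \tau_N$ be the projection.
As $V_0$ generates $\tau$ and $G = P \cN K_c$, it is enough to prove that $\phi(n V_0) = 0$ for all $n \in \cN$.

Let $b$ be contracting for $P$, and choose a minimal gallery from $nc$ to $b^r n c$.
It has the form $n_0 c, n_1 c, n_2 c, \dotsc$ with $n_0 = n$ and $n_j = n_{j-1} s_{x_j}$, where the $x_j$ are panels of $c$ in the factor $\Delta'$.
Every wall that it crosses separates $nc$ from $b^r nc$.
Since $b$ centralizes $M$ and contracts $N$, each step makes the intersection of the pro-$p$ Iwahori subgroup with some root group of $N$ smaller.
By (B2) this says that
\[
n_{j-1} U_{a_{x_j}} n_{j-1}^{-1} \, \subseteq \, N \qquad \text{for all } j \, .
\]
The proper standard parabolic subgroups of an irreducible affine Weyl group are finite, so for large $r$ the panel $x_0$ occurs among the $x_j$.
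Let $j$ be the first index such that $x_j$ does not have property (2).
Then $n V_0 = n_{j-1} V_0$, and property (1) for $x_j$ gives $\phi(n_{j-1} V_0) = 0$.
\end{proof}

\section{The Classification} \label{sec-classification}

\subsection{Triples}

Until Corollary \ref{cor-supercuspidal} we use cuspidal representations in place of supercuspidal ones.
Thus a \emph{triple} $(J, \sigma, Q)$ consists of a subset $J \subseteq \Delta$, a cuspidal representation $\sigma$ of $M_J$ and a set $Q$ with $J \subseteq Q \subseteq \Delta(\sigma)$, where $\Delta(\sigma)$ is defined as in the introduction.

For such $Q$ the group $H_{Q \setminus J}$ is normal in $M_Q = M_J H_{Q \setminus J}$ and meets $M_J$ in $Z \cap H_{Q \setminus J}$.
By Lemma \ref{lem-generation} the representation $\sigma$ therefore extends uniquely to a representation $e_Q(\sigma)$ of $M_Q$ that is trivial on $H_{Q \setminus J}$.
If $K \subseteq M_Q$ is a compact open subgroup with an Iwahori decomposition with respect to $P_J \cap M_Q$, then $e_Q(\sigma)^K = \sigma^{K \cap M_J}$.
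So $e_Q(\sigma)$ is smooth and admissible.

With $D = \Delta(\sigma)$ we set
\[
\St_Q^D \, \coloneqq \, \Ind_Q^D \one \Big/ \sum_{Q \subsetneq Q' \subseteq D} \Ind_{Q'}^D \one
\qquad \text{and} \qquad
I(J, \sigma, Q) \, \coloneqq \, \Ind_D \bigl( e_D(\sigma) \otimes \St_Q^D \bigr) \, .
\]
We need the following theorem of Ly \cite{Ly}, proved for split groups by Gro{\ss}e-Kl\"onne \cite{GK} and Herzig \cite{Her}.

\begin{theorem}[Ly] \label{thm-steinberg}
Let $\mathbf{H}$ be a connected reductive group over $F$.
Over any field of characteristic $p$, the generalized Steinberg representations $\St_Q$ of $\mathbf{H}(F)$ are irreducible, admissible and pairwise non-isomorphic.
The composition factors of $\Ind_Q \one$ are the $\St_{Q'}$ with $Q' \supseteq Q$, each occurring once.
\end{theorem}

\begin{lemma} \label{lem-triples}
Let $(J, \sigma, Q)$ be a triple and $D = \Delta(\sigma)$.
\begin{enumerate}
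\item The representation $e_D(\sigma) \otimes \St_Q^D$ of $M_D$ is irreducible and admissible.
Together with $J$ it determines $Q$ and the isomorphism class of $\sigma$.
\item The representation $\Ind_Q e_Q(\sigma)$ has $I(J, \sigma, Q)$ as a quotient.
It has a finite filtration whose graded pieces are the $I(J, \sigma, Q')$ for $Q \subseteq Q' \subseteq D$, each occurring once.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $H = H_{D \setminus J}$, and let $\mathbf{H}$ be the simply connected cover of the product of the isotropic simple factors of the Levi subgroup attached to $D \setminus J$.
The group $\mathbf{H}(F)$ is generated by its root groups \cite{PR}, so it has the same image in $\bfG(F)$ as $H$.
The spaces $(\bP_Q \cap M_D) \backslash M_D$ are the flag varieties of $\mathbf{H}(F)$.
Theorem \ref{thm-steinberg} thus shows that the $\St_Q^D$ are pairwise non-isomorphic and absolutely irreducible under $H$, with endomorphism ring $C$.

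As $H$ acts trivially on $e_D(\sigma)$, every subrepresentation of $\pi = e_D(\sigma) \otimes \St_Q^D$ has the form $W \otimes \St_Q^D$ with $W \subseteq e_D(\sigma)$ stable under $M_D$.
So $\pi$ is irreducible.
Its restriction to $H$ determines $Q$, and $e_D(\sigma) \cong \Hom_H(\St_Q^D, \pi)$.

Let $K \subseteq M_D$ be an open pro-$p$ subgroup.
It contains the lift $K'$ of the image of an open pro-$p$ subgroup of $\mathbf{H}(F)$.
Since $K' \subseteq \mu H$ and $p \nmid |\mu|$, the group $K'$ acts trivially on $e_D(\sigma)$.
The space $(\St_Q^D)^{K'}$ is finite-dimensional, hence fixed by an open subgroup $K'' \subseteq K$.
Then $\pi^K \subseteq e_D(\sigma)^{K''} \otimes (\St_Q^D)^{K'}$ is finite-dimensional, which completes the proof of (1).

For (2), note that $\Ind_Q^D e_Q(\sigma) \cong e_D(\sigma) \otimes \Ind_Q^D \one$ and apply Theorem \ref{thm-steinberg}.
\end{proof}

We also need the Jacquet modules of induced representations.
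For $\mu = 1$ this computation is in \cite{Vig2}.

\begin{lemma} \label{lem-geometric}
For $Q, D \subseteq \Delta$ and a representation $W$ of $M_Q$ there is a natural isomorphism
\[
\Jac_D \Ind_Q W \, \cong \, \Ind_{Q \cap D}^D \Jac_{Q \cap D}^Q W \, .
\]
In particular $\Ind_D$ is fully faithful.
\end{lemma}

\begin{proof}
Let $\bU = \bN_{\emptyset}$.
The compactly supported sections on a Bruhat cell $\bP_Q w \bU$ form the space $C_c^{\infty}(\bU_w, W)$, on which $\bU_w = \bU \cap w^{-1} N_Q w$ acts by translations.

Suppose that $w \notin W_Q W_D$.
We claim that $\bN_D \not\subseteq w^{-1} \bP_Q w$.
Both conditions depend only on $W_Q w W_D$, so we may take $w$ of minimal length in this double coset.
Then $w$ sends the negative roots of $M_D$ to negative roots, and it sends no negative root to a positive root of $M_Q$.
If $\bN_D \subseteq w^{-1} \bP_Q w$, then $w$ preserves the set of negative roots and so $w = 1$, a contradiction.

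Hence some root group $U_a$ of $\bN_D$ lies in $\bU_w$.
The coinvariants $C_c^{\infty}(U_a)_{U_a}$ vanish, because the characteristic function of a compact open subgroup is a sum of $p$ translates of a single function.
As $\bU_w \cong (\bU_w/U_a) \times U_a$ as a $U_a$-space, the cell has no $\bN_D$-coinvariants.

By right exactness we may therefore replace $\Ind_Q W$ by its restriction to the closed subset $\bP_Q \bP_D$.
This restriction is the induction of $W$ from $\bP_Q \cap M_D$ to $M_D$.
The group $\bN_D$ acts on the values of these functions through $\bN_D \cap M_Q$, and taking coinvariants gives the formula.
For $Q = D$ it says that the counit $\Jac_D \Ind_D W \to W$ is an isomorphism.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{prop} \label{prop-quotient}
Every irreducible admissible representation $\pi$ of $G$ is a quotient of $\Ind_Q e_Q(\sigma)$ for some triple $(J, \sigma, Q)$.
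\end{prop}

\begin{proof}
Choose $Q \subseteq \Delta$ minimal with $\R_Q \pi \neq 0$.
By Corollary \ref{cor-criterion} the representation $\R_Q \pi$ is admissible, so it contains an irreducible admissible $\tau$.
By adjunction $\pi$ is a quotient of $\Ind_Q \tau$.
For $Q' \subsetneq Q$ we have $\R_{Q'}^Q \tau \subseteq \R_{Q'} \pi = 0$.
So Theorem \ref{thm-dichotomy} applies to the representation $\tau$ of $M_Q$.

Let $J$ be the union of the components $\Delta'$ of $Q$ such that $H_{\Delta'}$ acts non-trivially, and let $\sigma = \tau|_{M_J}$.
As $H_{Q \setminus J}$ acts trivially, $\sigma$ is irreducible and admissible, $Q \subseteq \Delta(\sigma)$ and $\tau = e_Q(\sigma)$.

It remains to check that $\sigma$ is cuspidal.
For $\alpha \in J$ the parabolic subgroups of $M_J$ and $M_Q$ attached to $J \setminus \{\alpha\}$ and $Q \setminus \{\alpha\}$ have the same unipotent radical.
A contracting element for the second is contracting for the first.
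Thus $\Jac_{J \setminus \{\alpha\}}^J \sigma = 0$ by Theorem \ref{thm-dichotomy}, and $\R_{J \setminus \{\alpha\}}^J \sigma = 0$ by condition (3) of Corollary \ref{cor-criterion}.
\end{proof}

\begin{theorem} \label{thm-classification}
The representations $I(J, \sigma, Q)$ are irreducible and admissible.
Every irreducible admissible representation of $G$ is isomorphic to $I(J, \sigma, Q)$ for a triple that is unique up to replacing $\sigma$ by an isomorphic representation.
\end{theorem}

\begin{proof}
Admissibility follows from Lemma \ref{lem-triples}.
For the rest we use induction on $|\Delta|$, so we assume the theorem for all proper Levi subgroups.

\emph{Step 1.}
Let $(J, \sigma, Q)$ be a triple with $D = \Delta(\sigma) \neq \Delta$, let $(J_1, \sigma_1, Q_1)$ be any triple, and let
\[
\varphi \colon \Ind_{Q_1} e_{Q_1}(\sigma_1) \longrightarrow I(J, \sigma, Q)
\]
be a non-zero map.
We claim that $J_1 = J$, $\sigma_1 \cong \sigma$ and $Q_1 \subseteq Q$, and that $\varphi$ is surjective.

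Put $\tau = e_D(\sigma) \otimes \St_Q^D$.
By adjunction and Lemma \ref{lem-geometric} we obtain a non-zero map
\[
\Ind_{Q_1 \cap D}^D \Jac_{Q_1 \cap D}^{Q_1} e_{Q_1}(\sigma_1) \longrightarrow \tau \, .
\]
Since $\sigma_1$ is cuspidal, the Jacquet module on the left vanishes unless $J_1 \subseteq D$.
So $J_1 \subseteq D$, and the Jacquet module is $e_{Q_1 \cap D}(\sigma_1)$.
By Lemma \ref{lem-triples} and the theorem for $M_D$, the representation $\tau$ is attached to a triple $(J_1, \sigma_1, Q')$ for $M_D$ with $Q' \supseteq Q_1 \cap D$.
It is also attached to $(J, \sigma, Q)$.
Uniqueness for $M_D$ gives $J_1 = J$, $\sigma_1 \cong \sigma$ and $Q' = Q$.

It follows that $Q_1 \subseteq \Delta(\sigma_1) = D$, and so $Q_1 \subseteq Q$.
As $\Ind_D$ is fully faithful, $\varphi$ is induced from a non-zero map $\Ind_{Q_1}^D e_{Q_1}(\sigma_1) \to \tau$.
This map is surjective because $\tau$ is irreducible, which proves the claim.

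\emph{Step 2.}
We show that $I(J, \sigma, Q)$ is irreducible.
If $\Delta(\sigma) = \Delta$, this is Lemma \ref{lem-triples}.
Otherwise choose an irreducible subrepresentation.
By Proposition \ref{prop-quotient} it is the image of a map $\varphi$ as in Step 1, so it is the whole representation.

Proposition \ref{prop-quotient} and Lemma \ref{lem-triples} now show that every irreducible admissible representation is attached to some triple.

\emph{Step 3.}
Suppose that $\pi = I(J, \sigma, Q) \cong I(J_1, \sigma_1, Q_1)$.
If $\Delta(\sigma) \neq \Delta$, then Step 1 gives $J_1 = J$, $\sigma_1 \cong \sigma$ and $Q_1 \subseteq Q$.
Then also $\Delta(\sigma_1) \neq \Delta$, and symmetry gives $Q_1 = Q$.

We may therefore assume that $\Delta(\sigma) = \Delta(\sigma_1) = \Delta$.
By Lemma \ref{lem-triples} it suffices to recover $J$ from $\pi = e_{\Delta}(\sigma) \otimes \St_Q^{\Delta}$.
The set $J$ is a union of components of $\Delta$.
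We claim that a component $\Delta'$ lies in $J$ if and only if $H_{\Delta'}$ acts non-trivially on $\pi$ and $\R_{\Delta \setminus \{\alpha\}} \pi = 0$ for all $\alpha \in \Delta'$.

Suppose that $\Delta' \subseteq J$.
The group $H_{\Delta'}$ acts trivially on $\St_Q^{\Delta}$, and non-trivially on the cuspidal representation $\sigma$.
For $\alpha \in \Delta'$, an element $b$ contracting for $P_{\Delta \setminus \{\alpha\}}$ centralizes $H_{\Delta \setminus J}$, so it too acts trivially on $\St_Q^{\Delta}$.
With $N_0 = K_c \cap N_{\Delta \setminus \{\alpha\}}$, the operator $T_b$ thus acts on $\pi^{N_0} = \sigma^{N_0} \otimes \St_Q^{\Delta}$ through the first factor.
Applying Corollary \ref{cor-criterion} to $\sigma$ and then to $\pi$ gives $\R_{\Delta \setminus \{\alpha\}} \pi = 0$.

Suppose that $\Delta' \not\subseteq J$.
If $\Delta' \subseteq Q$, then $H_{\Delta'}$ acts trivially on $\pi$.
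If there is $\alpha \in \Delta' \setminus Q$, then $\pi$ is a quotient of a representation induced from $\Delta \setminus \{\alpha\}$, so $\R_{\Delta \setminus \{\alpha\}} \pi \neq 0$.
\end{proof}

\subsection{Consequences}

The next corollary shows that our triples are those of the introduction, and so completes the proof of Theorem \ref{A}.

\begin{cor} \label{cor-supercuspidal}
For an irreducible admissible representation $\pi$ of $G$ the following are equivalent.
\begin{enumerate}
\item $\pi$ is supercuspidal.
\item $\pi$ is cuspidal.
\item For each maximal parabolic subgroup the operator $T_b$ is nilpotent on $\pi^{K_c}$, and for no component $\Delta'$ of $\Delta$ does $H_{\Delta'}$ act trivially on $\pi$.
\end{enumerate}
\end{cor}

\begin{proof}
Conditions (2) and (3) are equivalent by Corollary \ref{cor-criterion} and Theorem \ref{thm-dichotomy}.

If $\pi$ is not cuspidal, then its triple $(J, \sigma, Q)$ has $J \neq \Delta$.
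As $\pi$ is a subquotient of $\Ind_J \sigma$, it is not supercuspidal.

Conversely, let $\pi$ be a subquotient of $\Ind_L \tau$ with $L \neq \Delta$ and $\tau$ irreducible admissible.
Then $\tau$ is a subquotient of $\Ind_J^L \sigma$ for a cuspidal $\sigma$, and so $\pi \cong I(J, \sigma, Q)$ for some $Q$.
A cuspidal $\pi$ is attached to the triple $(\Delta, \pi, \Delta)$, so uniqueness shows that $\pi$ is not cuspidal.
\end{proof}

We write $I_L(J, \sigma, Q)$ for the representation of $M_L$ attached to a triple for $M_L$, and continue to form $\Delta(\sigma)$ inside $\Delta$.

\begin{cor} \label{cor-length}
Let $\tau = I_L(J, \sigma, Q)$.
The composition factors of $\Ind_L \tau$ are the $I(J, \sigma, Q')$ with $Q' \subseteq \Delta(\sigma)$ and $Q' \cap L = Q$, each occurring once.
If $\mu$ acts faithfully on $\tau$ and $\mu \cap H_{\alpha} \neq 1$ for all $\alpha \in \Delta \setminus L$, then $\Ind_L \tau$ is irreducible.
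\end{cor}

\begin{proof}
Applying Lemma \ref{lem-triples} to $M_L$ and to $G$ gives two expressions for the class of $\Ind_Q e_Q(\sigma)$ in the Grothendieck group, namely
\[
\sum_{Q \subseteq Q_1 \subseteq \Delta(\sigma) \cap L} [\Ind_L I_L(J, \sigma, Q_1)] \, = \, \sum_{Q \subseteq Q' \subseteq \Delta(\sigma)} [I(J, \sigma, Q')] \, .
\]
The first assertion follows by descending induction on $Q$.

If $\mu$ acts faithfully on $\tau$, then it acts faithfully on $\sigma$.
A root $\alpha$ with $\mu \cap H_{\alpha} \neq 1$ then cannot lie in $\Delta(\sigma) \setminus J$.
Under the hypothesis of the second assertion we thus have $\Delta(\sigma) \subseteq L$.
\end{proof}

To make the last condition explicit, let $\bfG$ be split and let $G$ be a Brylinski--Deligne cover of degree $n$ prime to $p$, with quadratic form $\mathsf{Q}$.
Then $\mu \cap H_{\alpha}$ contains the powers $(x, y)_n^{\mathsf{Q}(\alpha^{\vee})}$ of all Hilbert symbols \cite{BD}, so it is non-trivial whenever $n \nmid \mathsf{Q}(\alpha^{\vee})$.
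For the Kazhdan--Patterson covers we have $\mathsf{Q}(\alpha^{\vee}) = \pm 1$.
If $n > 1$, their irreducible admissible genuine representations are therefore exactly the $\Ind_J \sigma$ with $\sigma$ genuine and supercuspidal, and the pair $(J, \sigma)$ is unique up to isomorphism.

\end{document}
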